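\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mc}{\mathcal}
\newcommand{\lin}{\operatorname{lin}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\rad}{\operatorname{rad}}

\begin{document}
\title{Quantum graphs: transitivity, tensor powers and the undecidability of zero-error communication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that no algorithm decides whether a quantum graph has Shannon capacity greater than one; equivalently, whether some number of uses of a memoryless quantum channel can send one bit with no error. Indeed, from a Turing machine and an integer $\kappa$ we compute a channel whose zero-error classical capacity is at least $\kappa$ bits if the machine halts, and is exactly zero otherwise. The entries of the Kraus matrices are rational multiples of monomials in the fixed phases $e^{i\sqrt p}$, for $p$ prime. Arithmetic with such entries is effective, and the problem is decidable at each fixed block length; the case of algebraic entries is left open. It follows that it is undecidable whether all tensor powers of a space of matrices are transitive. The main tool is a criterion for transitivity of tensor powers: a valuation turns arbitrary entangled inputs into real isotropic subspaces, which are then handled by matroid intersection. We link isotropic subspaces to the halting problem using the tailored games of Bowen, Chapman and Vidick.
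\end{abstract}

\section{Introduction}

Quantum graphs entered the subject through zero-error communication. A quantum channel $\Phi$ with Kraus operators $(E_j)$ has a \emph{confusability graph}, the operator system $S=\lin\{E_i^*E_j\}$, and $S$ alone determines how many messages $\Phi$ can carry with no error, \cite{duan, dsw}. Weaver placed these operator systems in the theory of quantum relations, \cite{weaver}. Daws, \cite{daws}, compares the resulting definitions with that of a quantum adjacency matrix, and studies the graphs and the morphisms which come from channels. The invariant which motivated the theory is the \emph{Shannon capacity} $\Theta(S)$, whose logarithm is the zero-error classical capacity $C_0(\Phi)$. The first thing one would like to know about it is whether $\Theta(S)>1$: can the channel, used as often as we please, send even one bit?

For a classical graph the answer is ``yes'' exactly when the graph is not complete. For quantum graphs, inputs may be entangled across uses, and two channels of zero capacity can have a tensor product of positive capacity, \cite{cch, duan}. In the language of \cite{dmr}, we have $\Theta(S)=1$ exactly when every tensor power of $S$ is \emph{transitive}, and transitivity does not pass to tensor products. Wolf, Cubitt and P\'erez-Garc\'ia, \cite[Section~2.7]{wcp}, observed that the question is decidable for a fixed number of uses. To our knowledge, it has remained open whether an algorithm exists when the number of uses is unrestricted.

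Several neighbouring problems are known to be hard. A one-shot version is QMA-complete, \cite{bs}. Positivity of the zero-error \emph{quantum} capacity can require arbitrarily many uses to detect, \cite{shirokov}. The capacity of a channel with memory is uncomputable, \cite{epg}, as is a one-shot zero-error capacity assisted by maximally entangled states, \cite{bmz}. Very recently Xiao, \cite{xiao}, showed that the ordinary quantum capacity of a memoryless channel is uncomputable, by separating two thresholds with entropy estimates; the channels below the lower threshold may still have positive capacity.

Fix the numbers $z_j=\exp(i\sqrt{p_j})$, where $p_j$ is the $j$th prime. Our main result, Theorem~\ref{thm:main}, gives an algorithm which takes a Turing machine and an integer $\kappa$, and returns a channel $\Phi$, the entries of whose Kraus matrices are rational multiples of monomials in the $z_j$, such that:
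\begin{itemize}
\item if the machine halts, then $C_0(\Phi)\geq\kappa$;
\item if the machine does not halt, then $C_0(\Phi)=0$.
\end{itemize}
Thus positivity of $C_0$ is equivalent to the halting problem, and $C_0$ cannot be approximated to within any additive error. Furthermore, no hierarchy of computable upper bounds, such as one might hope to build from the quantum Lov\'asz number \cite{dsw} or the Haemers bound \cite{gl}, can converge to the capacity. See Corollary~\ref{corr:main}.

Let us be clear about the role of the $z_j$. They do not depend upon the machine, and they hide no information: each channel is specified by finitely many integers, and equality in the field $\mathbb Q(z_1,z_2,\dots)$ is decidable. What we use is that they are algebraically independent, and the number of them which occur grows with the machine. We do not prove undecidability for channels with algebraic entries; see Remark~\ref{rem:algebraic}.

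The difficulty lies in the non-halting case. Here we must show that \emph{every} tensor power of a certain operator space is transitive, and we cannot do so by exhibiting a finite certificate, as a search for certificates would then solve the halting problem. After some preliminaries in Section~\ref{sec:capacity}, we associate in Section~\ref{sec:twisted} an operator space $L$ to a family of integer alternating forms on $\mathbb R^n$ and a number $c$. Theorem~\ref{thm:transitive} shows that all tensor powers of $L$ are transitive provided that, for each $k$, every real isotropic subspace of $(\mathbb R^n)^k$ has dimension at most $ck$. Theorem~\ref{thm:null} is a partial converse: a larger isotropic subspace with a suitable combinatorial basis gives a zero-error code. In Section~\ref{sec:isotropic} we show that these two situations cannot be told apart by an algorithm, and we collect the consequences in Section~\ref{sec:undec}.

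The one deep result which we use is the strengthening by Bowen, Chapman and Vidick, \cite{bcv}, of the theorem $\mathsf{MIP}^*=\mathsf{RE}$ of \cite{mipre}. The same result is the starting point of \cite{xiao}, where also, as here, the uses of the channel play the role of the points on which a permutation strategy acts. Our upper bound is algebraic, and is unrelated to the one given there. The twisting by alternating forms is that of a quantum torus, and isotropy has long played a role in the study of those algebras, compare \cite{mp}.

\subsection{Notational conventions}

All Hilbert spaces are finite-dimensional, with inner products $(\cdot|\cdot)$ linear on the right. For a finite set $I$, the space $\ell^2(I)$ has orthonormal basis $(\delta_x)$, and the corresponding matrix units are $e_{x,y}$. We set $[n]=\{1,\dots,n\}$, and write $\mathbb T$ for the unit circle. For $z\in\mathbb T^r$ and $w\in\mathbb Z^r$ we set $z^w=z_1^{w_1}\cdots z_r^{w_r}$. Logarithms are to base $2$.

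\section{Zero-error capacity}\label{sec:capacity}

We use the operator bimodule picture, \cite[Section~4]{daws}, over the algebra $\mc B(H)$. So a \emph{quantum graph} is a unital, self-adjoint subspace $S\subseteq\mc B(H)$.

\begin{definition}
Non-zero vectors $\xi_1,\dots,\xi_m\in H$ are \emph{independent} for $S$ when $(\xi_i|s\xi_j)=0$ for all $s\in S$ and $i\neq j$. The largest such $m$ is denoted by $\alpha(S)$, and the \emph{Shannon capacity} of $S$ is
\[ \Theta(S)=\sup_{k\geq1}\alpha(S^{\otimes k})^{1/k}. \]
A subspace $L\subseteq\mc B(H)$ is \emph{transitive} when for all non-zero $\xi,\eta\in H$ there is $l\in L$ with $(\xi|l\eta)\neq0$.
\end{definition}

Hence $\Theta(S)=1$ if and only if $S^{\otimes k}$ is transitive for each $k$. A \emph{channel} is a map $\Phi(x)=\sum_jE_jxE_j^*$ with $\sum_jE_j^*E_j=1$. It has the quantum graph $S_\Phi=\lin\{E_i^*E_j\}$, compare \cite[Section~6.2]{daws}, and its zero-error classical capacity is $C_0(\Phi)=\log\Theta(S_\Phi)$, see \cite{dsw}.

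Every quantum graph on $H$ comes from a channel, \cite[Lemma~2]{duan}. We need a version of this which controls the matrix entries.

\begin{lemma}\label{lem:channel}
Let $S\subseteq\mc B(H)$ be a quantum graph which is spanned by partial isometries $s_1,\dots,s_m$, listed with repetitions so that $2m=\ell^2$ for an integer $\ell$. Define $E_0,\dots,E_m:H\rightarrow H\otimes\mathbb C^2\otimes\mathbb C^m$ by
\[ E_0\xi=\frac1\ell\sum_{j=1}^m\xi\otimes\delta_1\otimes\delta_j,\qquad
E_j\xi=\frac1\ell\big(s_j\xi\otimes\delta_1+(1-s_j^*s_j)\xi\otimes\delta_2\big)\otimes\delta_j\quad(j\geq1). \]
These are the Kraus operators of a channel $\Phi$ with $S_\Phi=S$.
\end{lemma}
\begin{proof}
We have $E_0^*E_0=\frac12 1$. For distinct $i,j\geq1$ we have $E_j^*E_j=\ell^{-2}1$, $E_0^*E_j=\ell^{-2}s_j$ and $E_i^*E_j=0$. Both claims follow.
\end{proof}

Most of our work will be with a self-adjoint subspace $L\subseteq\mc B(H)$ which need not be unital. For $q\geq1$ we form the quantum graph
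\[ S_q(L)=\lin\{e_{i,i}\otimes x:i\in[q],\ x\in\mc B(H)\}+\mathbb M_q\otimes L\ \subseteq\ \mc B(\mathbb C^q\otimes H). \]

\begin{definition}
Let $0<\epsilon\leq1$. A non-zero $\psi\in H^{\otimes k}$ is \emph{$\epsilon$-null} for $L$ when $(\psi|(l_1\otimes\cdots\otimes l_k)\psi)=0$ for all $l_1,\dots,l_k\in\mc B(H)$ such that fewer than $\epsilon k$ of the $l_t$ lie outside $L$.
\end{definition}

\begin{proposition}\label{prop:flags}
Let $L\subseteq\mc B(H)$ be a self-adjoint subspace, and set $S=S_q(L)$.
\begin{enumerate}
\item If every tensor power of $L$ is transitive, then $\Theta(S)=1$.
\item If $L$ has an $\epsilon$-null vector in some $H^{\otimes k}$, then $\Theta(S)\geq q^\epsilon/2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Regard $S^{\otimes k}$ as acting on $\ell^2([q]^k)\otimes H^{\otimes k}$. It contains $e_{w,w'}\otimes l$ for all $w,w'\in[q]^k$ and $l\in L^{\otimes k}$. Given non-zero $\xi=\sum_w\delta_w\otimes\xi_w$ and $\eta=\sum_w\delta_w\otimes\eta_w$, choose $w,w'$ with $\xi_w\neq0$ and $\eta_{w'}\neq0$, and then $l$ with $(\xi_w|l\eta_{w'})\neq0$. This shows (1).

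For (2), let $W\subseteq[q]^k$ be maximal with the property that distinct members agree in fewer than $\epsilon k$ places. At most $2^kq^{k-\epsilon k}$ words agree with a given word in $\epsilon k$ or more places, so by maximality $|W|\geq(q^\epsilon/2)^k$. The off-diagonal blocks of a member of $S$ lie in $L$. So if $\psi$ is $\epsilon$-null, the vectors $\delta_w\otimes\psi$, for $w\in W$, are independent for $S^{\otimes k}$.
\end{proof}

\section{Twisted operator spaces}\label{sec:twisted}

We now introduce the operator spaces which we shall study.

\begin{definition}\label{defn:datum}
A \emph{twisting datum} consists of:
\begin{enumerate}
\item a partition of $[n]$ into non-empty \emph{blocks} $B_1,\dots,B_N$, and a set $D\subseteq[n]$ of \emph{marked} coordinates;
\item alternating bilinear forms $\omega_1,\dots,\omega_r$ on $V=\mathbb R^n$, taking integer values on $\mathbb Z^n$, such that $\omega_j(x,y)=0$ whenever $x$ and $y$ are both supported in one and the same block;
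\item an integer $c\geq0$.
\end{enumerate}
\end{definition}

Write $\omega=(\omega_1,\dots,\omega_r)$. For $x=(x_t)$ and $y=(y_t)$ in $V^k$ we set $\omega(x,y)=\sum_t\omega(x_t,y_t)$, and we also think of $x$ as a function on $[k]\times[n]$. A real subspace $\Lambda\subseteq V^k$ is \emph{isotropic} when $\omega$ vanishes on $\Lambda\times\Lambda$.

Let $I=\{0,1\}^n\subseteq V$ and $H=\ell^2(I)$. We consider two kinds of subset of $I\times I$, and call them both \emph{cells}.
\begin{itemize}
\item Given $a\in I$ and $A\subseteq[n]$ with $|A|\leq c$, we have the \emph{diagonal cell} $\{(x,x):x|_A=a|_A\}$.
\item Given distinct $a,b\in I$, let $B_i$ be the first block on which $a$ and $b$ differ. The \emph{exchange cell} $C(a,b)$ consists of the pairs obtained from $(a,b)$ by exchanging the entries $a(s)$ and $b(s)$, for $s$ in an arbitrary subset of $B_i$.
\end{itemize}
Notice that the set of coordinates at which $x$ and $y$ differ is the same for all $(x,y)$ in a given cell. In particular, within a cell each of $x,y$ determines the other.

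\begin{definition}
Let $z\in\mathbb T^r$, and set $\chi(x)=(-1)^{\sum_{s\in D}x(s)}$ for $x\in I$. For $C\subseteq I\times I$ define
\[ l_C=\sum_{(x,y)\in C}\chi(x)\,z^{\omega(x,y)}\,e_{x,y}. \]
The \emph{twisted operator space} of the datum is $L_z=\lin\{l_C:C\text{ is a cell}\}\subseteq\mc B(H)$.
\end{definition}

For a cell $C$, the matrix $l_C$ has at most one non-zero entry in each row and column. So $l_C$ is a partial isometry, and $l_C^*l_C$ is a diagonal projection. The reflection $C'=\{(y,x):(x,y)\in C\}$ is again a cell, and $\chi(x)\chi(y)$ is constant on $C$. As $\omega$ is alternating, it follows that $l_C^*=\pm l_{C'}$. Hence $L_z$ is self-adjoint.

Set $\chi(x)=\prod_t\chi(x_t)$ for $x\in I^k$. Then for $\xi,\eta\in H^{\otimes k}=\ell^2(I^k)$ we have
\begin{equation}\label{eq:pairing}
\big(\xi\big|(l_{C_1}\otimes\cdots\otimes l_{C_k})\eta\big)
=\sum\chi(x)\,z^{\omega(x,y)}\,\overline{\xi(x)}\,\eta(y),
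\end{equation}
where the sum is over those $x,y\in I^k$ with $(x_t,y_t)\in C_t$ for every $t$.

\subsection{From isotropy to transitivity}

Our aim is to choose the cells so that one term of \eqref{eq:pairing} cannot be cancelled by the others. We first give a form of Rado's theorem on independent transversals, \cite{rado}. For $J\subseteq R$ we regard $V^J$ as a subspace of $V^R$.

\begin{lemma}\label{lem:rado}
Let $R$ be a finite set, and let $\Lambda\subseteq V^R$ be a subspace with $\dim(\Lambda\cap V^J)\leq c|J|$ for all $J\subseteq R$. There are sets $A_t\subseteq[n]$ with $|A_t|\leq c$, for $t\in R$, such that if $u\in\Lambda$ and $u_t$ vanishes on $A_t$ for each $t$, then $u=0$.
\end{lemma}
\begin{proof}
For $A\subseteq G=R\times[n]$, let $A_t=\{s:(t,s)\in A\}$. Let $\rho_1(A)$ be the rank of the restrictions to $\Lambda$ of the coordinate functionals indexed by $A$, and let $\rho_2(A)=\sum_t\min(c,|A_t|)$. These are the rank functions of two matroids on $G$, and we seek a common independent set of size $\dim\Lambda$. By the matroid intersection theorem, \cite{edmonds}, the largest size of a common independent set is $\min_A\big(\rho_1(G\setminus A)+\rho_2(A)\big)$.

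Given $A$, let $J=\{t:|A_t|\geq c\}$ and $A'=A\setminus(J\times[n])$, so that $\rho_2(A)=c|J|+|A'|$. Then
\[ \rho_1(G\setminus A)+|A'|\geq\rho_1\big((R\setminus J)\times[n]\big)=\dim\Lambda-\dim(\Lambda\cap V^J)\geq\dim\Lambda-c|J|. \]
So the minimum is at least $\dim\Lambda$, as required.
\end{proof}

Suppose that $z_1,\dots,z_r$ are algebraically independent over $\mathbb Q$. Order $\mathbb Z^r$ lexicographically, and send a non-zero Laurent polynomial in the $z_j$ to the least exponent occurring in it. This defines a valuation on $\mathbb Q(z_1,\dots,z_r)$. By Chevalley's extension theorem, \cite[Section~3.1]{ep}, it extends to $\mathbb C$. We hence obtain a totally ordered abelian group $\Gamma\supseteq\mathbb Z^r$ and a homomorphism $\nu:\mathbb C^\times\rightarrow\Gamma$ with
\[ \nu(\pm z^w)=w\quad(w\in\mathbb Z^r),\qquad
\nu(\lambda+\lambda')\geq\min(\nu(\lambda),\nu(\lambda'))\quad(\lambda,\lambda',\lambda+\lambda'\neq0). \]
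In particular, a finite sum of non-zero numbers is non-zero if exactly one of its terms has least valuation.

\begin{theorem}\label{thm:transitive}
Let $z\in\mathbb T^r$ have algebraically independent entries. Suppose that, for each $k\geq1$, every isotropic subspace of $V^k$ has dimension at most $ck$. Then $L_z^{\otimes k}$ is transitive for each $k\geq1$.
\end{theorem}
\begin{proof}
Let $\xi,\eta\in\ell^2(I^k)$ be non-zero. For $x$ in the support of $\xi$ and $y$ in the support of $\eta$, set
\[ F(x,y)=\nu\big(\overline{\xi(x)}\big)+\nu(\eta(y))+\omega(x,y)\in\Gamma, \]
which is the valuation of the corresponding term in \eqref{eq:pairing}. By bilinearity,
\begin{equation}\label{eq:square}
F(x,y)+F(x',y')-F(x,y')-F(x',y)=\omega(x-x',y-y').
\end{equation}
Let $\mu$ be the least value of $F$, and let $\mc M$ be the set of pairs at which it is attained. Choose $(a,b)\in\mc M$ such that $a$ and $b$ differ in as few points of $[k]\times[n]$ as possible. Let $T=\{t:a_t\neq b_t\}$ and $R=[k]\setminus T$. For $t\in T$ we take $C_t=C(a_t,b_t)$. It remains to choose $C_t$ for $t\in R$. Set
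\[ \mc C=\big\{(x,y)\in\mc M:\ (x_t,y_t)\in C_t\ \ (t\in T),\quad x_t=y_t\ \ (t\in R)\big\}, \]
and notice that $(a,b)\in\mc C$.

Let $(x,y),(x',y')\in\mc C$. For $t\in R$ we have $y_t-y_t'=x_t-x_t'$. For $t\in T$, the sum of the two members of a pair is constant on $C_t$, and so $y_t-y_t'=-(x_t-x_t')$. As $\omega$ is alternating, the right-hand side of \eqref{eq:square} vanishes, and so $F(x,y')+F(x',y)=2\mu$. Neither summand is less than $\mu$. We conclude that
\begin{equation}\label{eq:rectangle}
(x,y),(x',y')\in\mc C\quad\implies\quad(x,y')\in\mc M.
\end{equation}

In particular, the four pairs $(x,y')$, $(a,b)$, $(x,b)$ and $(a,y')$ are all in $\mc M$. A second use of \eqref{eq:square} now shows that $\omega(x-a,y'-b)=0$, in $\Gamma$ and hence in $\mathbb Z^r$. With $u=x-a$ and $u'=x'-a$, this says that
\[ \sum_{t\in R}\omega(u_t,u_t')-\sum_{t\in T}\omega(u_t,u_t')=0. \]
For $t\in T$, both $u_t$ and $u_t'$ are supported in the first block on which $a_t$ and $b_t$ differ. So each term of the second sum is zero, by Definition~\ref{defn:datum}(2). Thus the real span
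\[ \Lambda=\lin\big\{(x_t-a_t)_{t\in R}:(x,y)\in\mc C\big\}\subseteq V^R \]
is isotropic. For $J\subseteq R$, the space $\Lambda\cap V^J$ is an isotropic subspace of $V^J$, so by hypothesis has dimension at most $c|J|$. Let $(A_t)_{t\in R}$ be given by Lemma~\ref{lem:rado}, and for $t\in R$ take $C_t$ to be the diagonal cell determined by $a_t$ and $A_t$.

With these choices, $(a,b)$ contributes to \eqref{eq:pairing} a term of valuation $\mu$, and no term has smaller valuation. Suppose that $(x,y)$ also contributes a term of valuation $\mu$. Then $(x,y)\in\mc C$, and $x_t-a_t$ vanishes on $A_t$ for each $t\in R$. By the choice of the $A_t$, we have $x_t=a_t$ for all $t\in R$. So any point at which $x$ differs from $a$ is one where the entries of $a$ and $b$ have been exchanged, and at such a point $x$ agrees with $b$. If $x\neq a$, then $x$ and $b$ therefore differ in fewer points than $a$ and $b$ do. As $(x,b)\in\mc M$ by \eqref{eq:rectangle}, this contradicts the choice of $(a,b)$. So $x=a$, and hence $y=b$.

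Exactly one term of \eqref{eq:pairing} has least valuation, and so the sum is non-zero.
\end{proof}

\subsection{From packings to null vectors}

In the other direction, we need the isotropic subspace to have a combinatorial basis.

\begin{definition}\label{defn:packing}
A \emph{packing} in $V^k$ is a family $(v_p)_{p\in P}$ of $\{-1,0,1\}$-valued vectors, with pairwise disjoint supports and isotropic span, such that each $v_p$:
\begin{enumerate}
\item is supported in $[k]\times B_i$ for a single $i$, which we denote by $i(p)$;
\item has at most $n$ non-zero entries, exactly one of which lies in $[k]\times D$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:null}
Suppose that, for some $k\geq1$, there is a packing in $V^k$ with $|P|\geq(c+1)k$. Set $\epsilon=n^{-2N-1}$. Then for every $z\in\mathbb T^r$, the space $L_z$ has an $\epsilon$-null vector in $H^{\otimes k}$.
\end{theorem}
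\begin{proof}
Let $a\in I^k$ be the indicator function of the set of points at which some $v_p$ equals $-1$. For $\beta\in\{0,1\}^P$ set $x^\beta=a+\sum_p\beta_pv_p$. These are distinct members of $I^k$, and changing $\beta_p$ flips precisely those entries of $x^\beta$ which lie in the support of $v_p$. By Definition~\ref{defn:packing}(2) we have $\chi(x^\beta)=\chi(a)(-1)^{|\beta|}$, where $|\beta|=\sum_p\beta_p$. By isotropy, $\omega(x^\beta,x^\gamma)=\omega(a,x^\gamma)-\omega(a,x^\beta)$. Define
\[ \psi=\sum_\beta z^{-\omega(a,x^\beta)}\,\delta_{x^\beta}. \]

Let $Z\subseteq[k]$ have $|Z|<\epsilon k$, let $C_t$ be a cell for $t\notin Z$, and let $C_t\subseteq I\times I$ be a singleton for $t\in Z$. By linearity, it suffices to show that \eqref{eq:pairing} vanishes for such $(C_t)$ when $\xi=\eta=\psi$. The powers of $z$ cancel, and so we must show that
\begin{equation}\label{eq:signed}
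\sum_{(\beta,\gamma)\in\mc S}(-1)^{|\beta|}=0,\qquad\text{where}\qquad
\mc S=\big\{(\beta,\gamma):(x^\beta_t,x^\gamma_t)\in C_t\text{ for all }t\big\}.
\end{equation}
We may suppose that $\mc S$ is non-empty. The sets $C_t$ determine the points at which $x^\beta$ and $x^\gamma$ differ, and so $P'=\{p:\beta_p\neq\gamma_p\}$ is the same for all $(\beta,\gamma)\in\mc S$.

Say that $p\in P$ \emph{meets} $t\in[k]$ when $(v_p)_t\neq0$. Each $p$ meets at most $n$ indices. As the supports are disjoint, each index is met by at most $n$ members of $P$. Set $Z_0=Z$, and for $1\leq i\leq N$ let $Z_i$ be the union of $Z_{i-1}$ with the set of indices met by those $p\in P'$ which have $i(p)=i$. There are two cases.

Firstly, suppose that some $p\in P'$ meets no member of $Z_{i(p)-1}$. Let $p$ meet $t$. Then $t\notin Z$, and $B_{i(p)}$ is the first block on which $x^\beta_t$ and $x^\gamma_t$ differ. So $C_t$ is an exchange cell which allows exchanges within $B_{i(p)}$. Changing both $\beta_p$ and $\gamma_p$ has the effect of exchanging the entries of $x^\beta$ and $x^\gamma$ on the support of $v_p$. This is hence an involution of $\mc S$, and it changes the sign $(-1)^{|\beta|}$. So \eqref{eq:signed} holds.

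Secondly, suppose that every $p\in P'$ meets a member of $Z_{i(p)-1}$. Then $|Z_i|\leq(1+n(n-1))|Z_{i-1}|\leq n^2|Z_{i-1}|$ for each $i$, and so $|Z_N|\leq n^{2N}|Z|<k/n$. For $\beta\in\{0,1\}^P$, let $\beta'$ be obtained by changing the entries indexed by $P'$. Thus the sum in \eqref{eq:signed} is over those $\beta$ with $(x_t^\beta,x_t^{\beta'})\in C_t$ for all $t$. The $t$th condition involves only those $\beta_p$ for which $p$ meets $t$, so at most $n$ variables. If $t\notin Z_N$ then no member of $P'$ meets $t$, so $x^{\beta'}_t=x^\beta_t$ and $C_t$ is a diagonal cell. In this case the $t$th condition prescribes at most $c$ entries of $x^\beta_t$, and so involves at most $c$ variables. The total number of variables involved is at most
\[ ck+n|Z_N|<(c+1)k\leq|P|. \]
So some $\beta_p$ is unconstrained, and summing over it again gives \eqref{eq:signed}.
\end{proof}

\section{Isotropic subspaces}\label{sec:isotropic}

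We now show that the halting problem can be encoded in the choice between the hypotheses of Theorems~\ref{thm:transitive} and~\ref{thm:null}. We pass by way of linear systems whose coefficients are unknown orthogonal matrices.

\begin{definition}
A \emph{signed system} consists of a finite set $\Sigma$ of \emph{slots}, some of which are \emph{marked}, a finite set $\mc A$ of \emph{letters}, and a set $\mc R\subseteq\Sigma\times\mc A\times\Sigma\times\{\pm1\}$ of \emph{relations}. Given a family $O=(O_a)_{a\in\mc A}$ of real orthogonal $k\times k$ matrices, set
\[ \Sol(O)=\big\{\xi\in(\mathbb R^k)^\Sigma:\ \xi_{s'}=\varepsilon O_a\xi_s\text{ for all }(s,a,s',\varepsilon)\in\mc R\big\}. \]
For an integer $m\geq1$, we say that the system is:
\begin{enumerate}
\item \emph{$m$-small} when $\dim\Sol(O)\leq(m-\frac12)k$ for all $k$ and all $O$;
\item \emph{$m$-large} when, for some $k$ and some $O$, the space $\Sol(O)$ contains $mk$ vectors which are $\{-1,0,1\}$-valued and have pairwise disjoint supports, each having at most $|\Sigma|$ non-zero entries, exactly one of which lies in a marked slot.
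\end{enumerate}
\end{definition}

\subsection{From signed systems to alternating forms}

Fix a signed system and an integer $m$. Give $\mathbb R^k\oplus\mathbb R^k$ the symmetric bilinear form
\[ \big[(f,g),(f',g')\big]=f\cdot f'-g\cdot g'. \]
For a relation $\rho=(s,a,s',\varepsilon)$, write $a(\rho)=a$, and define $\pi_\rho:(\mathbb R^k)^\Sigma\rightarrow\mathbb R^k\oplus\mathbb R^k$ by $\pi_\rho\xi=(\xi_s,\varepsilon\xi_{s'})$. So $\xi$ satisfies $\rho$ exactly when $\pi_\rho\xi$ lies in the graph of $O_a$.

We construct a twisting datum. Set
\[ N=4|\mc R|+2,\qquad n=N|\Sigma|,\qquad c=Nm-1. \]
Identify $[n]$ with $[N]\times\Sigma$, let the blocks be $B_i=\{i\}\times\Sigma$, and mark each copy of each marked slot. A vector $x\in V^k$ is then a list $(x^1,\dots,x^N)$ of members of $(\mathbb R^k)^\Sigma$. For each $i<j$ in $[N]$, and each ordered pair of relations $\rho,\rho'$ with $a(\rho)=a(\rho')$, we take the form
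\begin{equation}\label{eq:forms}
(x,y)\mapsto\big[\pi_\rho x^i,\pi_{\rho'}y^j\big]-\big[\pi_\rho y^i,\pi_{\rho'}x^j\big].
\end{equation}
When $k=1$ this is an alternating form on $V$ with integer coefficients. As $i\neq j$, it vanishes when $x$ and $y$ are supported in the same block. For general $k$, the formula \eqref{eq:forms} gives the extension of this form to $V^k$ which we used in Section~\ref{sec:twisted}.

\begin{proposition}\label{prop:forms}
For this twisting datum:
\begin{enumerate}
\item if the system is $m$-large, then for some $k$ there is a packing in $V^k$ with $(c+1)k$ members;
\item if the system is $m$-small, then for each $k$, every isotropic subspace of $V^k$ has dimension at most $ck$.
\end{enumerate}
\end{proposition}
\begin{proof}
The form $[\cdot,\cdot]$ vanishes identically on the graph of an orthogonal matrix, and so $\Sol(O)^N$ is isotropic for any $O$. If the system is $m$-large, place a copy of the given $mk$ solutions in each of the $N$ blocks. This gives a packing with $Nmk=(c+1)k$ members, showing (1).

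For (2), let $\Lambda\subseteq V^k$ be isotropic. For $i\in[N]$ define
\[ \Lambda_i=\{x\in\Lambda:x^1=\dots=x^{i-1}=0\},\qquad G_i=\{x^i:x\in\Lambda_i\}\subseteq(\mathbb R^k)^\Sigma, \]
so that $\dim\Lambda=\sum_i\dim G_i$. If $i<j$, $x\in\Lambda_i$ and $y\in\Lambda_j$, then $y^i=0$. The vanishing of \eqref{eq:forms} hence gives $[\pi_\rho x^i,\pi_{\rho'}y^j]=0$ whenever $a(\rho)=a(\rho')$. Thus, for each letter $a$, the subspaces
\[ W_{a,i}=\sum_{\rho\,:\,a(\rho)=a}\pi_\rho(G_i)\ \subseteq\ \mathbb R^k\oplus\mathbb R^k\qquad(i\in[N]) \]
are mutually orthogonal for $[\cdot,\cdot]$.

Let $\rad W_{a,i}$ be the radical of the restriction of $[\cdot,\cdot]$ to $W_{a,i}$, and choose a complement to it in $W_{a,i}$, say of dimension $d_{a,i}$. For fixed $a$, these complements are non-degenerate and mutually orthogonal, and so their sum is direct. Hence
\begin{equation}\label{eq:ranks}
\sum_{i=1}^Nd_{a,i}\leq2k\qquad(a\in\mc A).
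\end{equation}
If $(f,g)\in\rad W_{a,i}$ then $f\cdot f=g\cdot g$. As we are working over $\mathbb R$, it follows that $\rad W_{a,i}$ is the graph of an isometry defined on a subspace of $\mathbb R^k$. Extend this to an orthogonal matrix $O^{(i)}_a$.

Consider those $\xi\in G_i$ with $\pi_\rho\xi\in\rad W_{a(\rho),i}$ for every $\rho\in\mc R$. They form a subspace of $G_i$ of codimension at most $\sum_\rho d_{a(\rho),i}$, and this subspace is contained in $\Sol(O^{(i)})$. As the system is $m$-small,
\[ \dim G_i\leq\big(m-\tfrac12\big)k+\sum_{\rho\in\mc R}d_{a(\rho),i}. \]
Summing over $i$, and using \eqref{eq:ranks}, we find that
\[ \dim\Lambda\leq N\big(m-\tfrac12\big)k+2|\mc R|k=(Nm-1)k=ck.\qedhere \]
\end{proof}

\subsection{From games to signed systems}

We recall what we need about tailored games, which were introduced in \cite{bclv, bcv}.

A \emph{tailored game} has a finite set of questions. To each question $x$ is attached a finite set $U_x$ of $\mathbb F_2$-valued variables, these sets being disjoint, and some of the variables are declared to be \emph{readable}. There is a probability distribution on pairs of questions, and we call a pair $e=(x,y)$ in its support an \emph{edge}. Set $U_e=U_x\cup U_y$. For each edge $e$, and each assignment $\gamma$ of values to the readable variables in $U_e$, the game specifies a system $\mc E_{e,\gamma}$ of equations
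\[ \lambda\cdot f=b\qquad(\lambda\in\mathbb F_2^{U_e},\ b\in\mathbb F_2) \]
in the unknown $f\in\mathbb F_2^{U_e}$. We include in $\mc E_{e,\gamma}$ the equations which say that $f$ extends $\gamma$. Then $f$ is \emph{accepted} when it solves $\mc E_{e,\gamma}$ for some, necessarily unique, $\gamma$.

A \emph{synchronous strategy} gives, for some $k$ and for each question $x$, projections $P^x_h\in\mathbb M_k$, indexed by $h\in\mathbb F_2^{U_x}$, which sum to $1$. It wins on the edge $e=(x,y)$ with probability
\[ p_e=\frac1k\sum_{f\text{ accepted}}\Tr\big(P^x_{f|U_x}P^y_{f|U_y}\big)\in[0,1], \]
and its \emph{value} is the expectation of $p_e$. A variable $a\in U_x$ has the observable $O_a=\sum_h(-1)^{h(a)}P^x_h$. The strategy is \emph{ZPC} when each $O_a$ is a signed permutation matrix, $O_a$ is diagonal for readable $a$, and for each edge $e$ the matrices $(O_a)_{a\in U_e}$ commute.

\begin{theorem}[{Bowen, Chapman and Vidick, \cite[Theorems~1.1 and~2.31]{bcv}}]\label{thm:bcv}
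There is an algorithm which, given a Turing machine, returns a tailored game. If the machine halts, then the game has a ZPC strategy of value $1$. If the machine does not halt, then every synchronous strategy has value at most $\frac12$.
\end{theorem}

In \cite{bcv} the game is described succinctly, and the algorithm runs in polynomial time. We have no need of this, and we suppose that the edges and the systems $\mc E_{e,\gamma}$ have been listed explicitly.

\begin{proposition}\label{prop:system}
There is an algorithm which, given a Turing machine, returns a signed system and an integer $m$. The system is $m$-large if the machine halts, and is $m$-small if it does not.
\end{proposition}
\begin{proof}
Take the game from Theorem~\ref{thm:bcv}, and let $m$ be the number of edges. The letters are the variables of the game, together with one further letter $\iota$. The slots are the triples $(e,\gamma,g)$, where $e$ is an edge, $\gamma$ is an assignment to the readable variables in $U_e$, and $g\in\mathbb F_2^{U_e}$. The marked slots are those with $g=0$.

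Relations will only link slots with the same $(e,\gamma)$, so we abbreviate $\xi_{(e,\gamma,g)}$ to $\xi_g$. We identify $a\in U_e$ with the corresponding basis vector of $\mathbb F_2^{U_e}$. For each $e,\gamma$ and $g$ we impose the relations
\begin{align}
\xi_{g+a}&=O_a\xi_g &&(a\in U_e),\label{eq:rel1}\\
\xi_g=O_\iota\xi_g,\qquad\xi_{g+\lambda}&=(-1)^bO_\iota\xi_g &&(\text{$\lambda\cdot f=b$ an equation of $\mc E_{e,\gamma}$}).\label{eq:rel2}
\end{align}
Given orthogonal matrices $O$, a set $U$ of variables, and $f\in\mathbb F_2^U$, we denote the joint eigenspace by
\[ K_f=\{\zeta\in\mathbb R^k:O_a\zeta=(-1)^{f(a)}\zeta\text{ for all }a\in U\}. \]

Suppose that the machine does not halt, and let $O$ be any family of orthogonal $k\times k$ matrices. Let $\xi\in\Sol(O)$, fix $(e,\gamma)$, and form the Fourier transform $\hat\xi_f=\sum_g(-1)^{g\cdot f}\xi_g$. By \eqref{eq:rel1} we have $\hat\xi_f\in K_f$. By \eqref{eq:rel2} we have $(-1)^{\lambda\cdot f}\hat\xi_f=(-1)^b\hat\xi_f$ for each equation, and so $\hat\xi_f=0$ unless $f$ solves $\mc E_{e,\gamma}$. The Fourier transform is injective, and so
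\begin{equation}\label{eq:soldim}
\dim\Sol(O)\leq\sum_e\ \sum_{f\in\mathbb F_2^{U_e}\text{ accepted}}\dim K_f.
\end{equation}
As the $O_a$ are orthogonal, for each question $x$ the spaces $K_h$, for $h\in\mathbb F_2^{U_x}$, are mutually orthogonal. We may hence choose projections $P^x_h$ summing to $1$, such that the image of $P_h^x$ contains $K_h$. This is a synchronous strategy. For $e=(x,y)$ and $f\in\mathbb F_2^{U_e}$, the space $K_f$ lies in the image of both $P^x_{f|U_x}$ and $P^y_{f|U_y}$, and so $\dim K_f\leq\Tr(P^x_{f|U_x}P^y_{f|U_y})$. Thus \eqref{eq:soldim} is at most $k\sum_ep_e$. The value is at most $\frac12$, so $p_e\leq\frac12$ for at least one edge, and hence $\dim\Sol(O)\leq(m-\frac12)k$. So the system is $m$-small.

Now suppose that the machine halts. Let $(O_a)$ be the observables of a ZPC strategy of value $1$, of size $k$ say, and set $O_\iota=1$. Fix an edge $e$. The $(O_a)_{a\in U_e}$ are commuting involutions, so $g\mapsto O^g=\prod_aO_a^{g(a)}$ is a representation of $\mathbb F_2^{U_e}$ by signed permutation matrices, and $\mathbb R^k=\bigoplus_fK_f$. As $p_e=1$, we have $K_f=0$ unless $f$ is accepted.

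Let $t\in[k]$. The readable observables are diagonal, and so there is a unique $\gamma$ with $O_a\delta_t=(-1)^{\gamma(a)}\delta_t$ for all readable $a\in U_e$. Then $\delta_t$ lies in the sum of those $K_f$ for which $f$ solves $\mc E_{e,\gamma}$. Hence $O^\lambda\delta_t=(-1)^b\delta_t$ for each equation $\lambda\cdot f=b$ of this system. Define $\xi^{e,t}$ to equal $O^g\delta_t$ in the slot $(e,\gamma,g)$, for each $g$, and to be zero in all other slots. Then \eqref{eq:rel1} and \eqref{eq:rel2} hold, and so $\xi^{e,t}\in\Sol(O)$.

The vector $\xi^{e,t}$ has a single non-zero entry, equal to $\pm1$, in each slot $(e,\gamma,g)$, and exactly one of these slots is marked. As each $O^g$ is a signed permutation, the $mk$ vectors $\xi^{e,t}$ have pairwise disjoint supports. So the system is $m$-large.
\end{proof}

\section{Undecidability}\label{sec:undec}

We first say exactly how a channel is to be presented to an algorithm.

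\begin{definition}
A \emph{monomial family} is a finite list of matrices $E_j(z)$, each entry of which has the form $\lambda z^w$ with $\lambda\in\mathbb Q$ and $w\in\mathbb Z^r$, such that $\sum_jE_j(z)^*E_j(z)=1$ for all $z\in\mathbb T^r$. We write $\Phi_z$ for the channel with Kraus operators $E_j(z)$. A \emph{monomial channel} is a channel $\Phi_z$ with $z_j=\exp(i\sqrt{p_j})$ for each $j$, presented by giving the family.
\end{definition}

The algebraic numbers $i\sqrt{p_j}$ are linearly independent over $\mathbb Q$. So by the Lindemann--Weierstrass theorem, \cite[Theorem~1.4]{baker}, these particular $z_j$ are algebraically independent.

\begin{theorem}\label{thm:main}
There is an algorithm which, given a Turing machine and an integer $\kappa\geq1$, returns a monomial family $(\Phi_z)_{z\in\mathbb T^r}$ such that:
\begin{enumerate}
\item if the machine halts, then $C_0(\Phi_z)\geq\kappa$ for every $z\in\mathbb T^r$;
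\item if the machine does not halt, then $C_0(\Phi_z)=0$ whenever $z$ has algebraically independent entries.
\end{enumerate}
In particular, the associated monomial channel has $C_0\geq\kappa$ in the first case, and $C_0=0$ in the second.
\end{theorem}
\begin{proof}
Use Proposition~\ref{prop:system} to compute a signed system, and form the twisting datum of Proposition~\ref{prop:forms}, with twisted operator space $L_z$. Set $\epsilon=n^{-2N-1}$ and $q=2^{(\kappa+1)/\epsilon}$, and let $S_z=S_q(L_z)$.

The quantum graph $S_z$ is spanned by the matrices $e_{i,i}\otimes e_{x,y}$ and $e_{i,j}\otimes l_C$, for cells $C$. Each of these is a partial isometry $s$ whose non-zero entries have the form $\pm z^w$, and for which $s^*s$ is a diagonal projection which does not depend on $z$. So Lemma~\ref{lem:channel} gives a monomial family with $S_{\Phi_z}=S_z$.

If the machine halts, then by Propositions~\ref{prop:system} and~\ref{prop:forms}(1), Theorem~\ref{thm:null} applies. So $L_z$ has an $\epsilon$-null vector, and Proposition~\ref{prop:flags}(2) gives $\Theta(S_z)\geq q^\epsilon/2=2^\kappa$.

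If the machine does not halt, then by Propositions~\ref{prop:system} and~\ref{prop:forms}(2), Theorem~\ref{thm:transitive} applies. So all tensor powers of $L_z$ are transitive, and Proposition~\ref{prop:flags}(1) gives $\Theta(S_z)=1$.
\end{proof}

Recall that a real-valued function is \emph{upper semicomputable} when it is the pointwise infimum of a uniformly computable sequence of rational-valued functions.

\begin{corollary}\label{corr:main}
For monomial channels $\Phi$, the following hold.
\begin{enumerate}
\item The set of $\Phi$ with $C_0(\Phi)>0$ is recursively enumerable, and is many-one complete among such sets. In particular, it is not decidable.
\item When $C_0(\Phi)>0$, the least $k$ with $\alpha(S_\Phi^{\otimes k})\geq2$ is not bounded by any computable function of the presentation of $\Phi$.
\item Any upper semicomputable function $f$ with $f\geq C_0$ is unbounded on $\{\Phi:C_0(\Phi)=0\}$. In particular, no algorithm approximates $C_0$ to within any fixed additive error.
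\end{enumerate}
\end{corollary}
\begin{proof}
For fixed $k$, that $\alpha(S_\Phi^{\otimes k})\geq2$ means that a finite system of bilinear equations in $\overline\xi$ and $\eta$ has a complex solution with both vectors non-zero. The coefficients lie in $\mathbb Q(z_1,\dots,z_r)$, which is a field of rational functions, and so this is decidable by elimination theory. Searching over $k$ shows that the set in (1) is recursively enumerable, and Theorem~\ref{thm:main} reduces the halting problem to it. A computable bound as in (2) would make this search finite, contradicting (1).

For (3), suppose that $f(\Phi)<\kappa$ whenever $C_0(\Phi)=0$. Apply Theorem~\ref{thm:main} with this $\kappa$. Then the machine fails to halt if and only if $f(\Phi)<\kappa$, and this is a recursively enumerable condition, which is impossible. Finally, given an approximation to $C_0$ with error at most $\theta\in\mathbb N$, adding $\theta$ gives a computable upper bound which is at most $2\theta$ whenever $C_0=0$.
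\end{proof}

The next statement makes no mention of channels. In the terminology of \cite{cch}, it says that \emph{strong unextendibility} of a subspace is undecidable.

\begin{corollary}
There is no algorithm which, given finitely many square matrices whose entries are $0$ or signed monomials in the numbers $\exp(i\sqrt{p_j})$, decides whether every tensor power of their linear span is transitive.
\end{corollary}
\begin{proof}
Use the matrices $l_C$ which span $L_z$ in the proof of Theorem~\ref{thm:main}. If the machine does not halt then all tensor powers are transitive. If it halts, then an $\epsilon$-null vector $\psi\in H^{\otimes k}$ has $(\psi|l\psi)=0$ for all $l\in L_z^{\otimes k}$.
\end{proof}

\begin{remark}
Corollary~\ref{corr:main} can also be read as a statement about morphisms, in the sense of \cite[Section~7]{daws}. Consider a UCP map $\mc B(H)\rightarrow\mathbb C^2\subseteq\mathbb M_2$ with Kraus operators $b_j:\mathbb C^2\rightarrow H$. The pullback of $S$ along this map is the empty graph exactly when $(b_i\delta_1|sb_j\delta_2)=0$ for all $s\in S$ and all $i,j$. Such a map exists if and only if $\alpha(S)\geq2$. So it is undecidable whether some tensor power of a given quantum graph pulls back to the empty graph on two vertices.
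\end{remark}

\begin{remark}\label{rem:algebraic}
The choice of the numbers $\exp(i\sqrt{p_j})$ is immaterial. Almost every $z\in\mathbb T^r$ has algebraically independent entries. So Theorem~\ref{thm:main} also shows that, from the rational data of a monomial family, one cannot decide between ``every member has capacity at least $\kappa$'' and ``almost every member has capacity zero''.

It would be very desirable to have the same result for a single channel with algebraic entries. Theorem~\ref{thm:null} holds for all $z$, and algebraic independence is used only in the construction of $\nu$, where it makes the values $\nu(z_1),\dots,\nu(z_r)$ linearly independent over $\mathbb Z$. This is what allows one valuation to enforce isotropy for all of the forms $\omega_j$ at once. A valuation on a number field has rank at most one, and so our argument would then see only a single linear combination of the forms. We do not know whether Theorem~\ref{thm:transitive} remains true for suitably chosen algebraic $z$.
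\end{remark}

\begin{thebibliography}{99}

\bibitem{baker} A. Baker, \emph{Transcendental number theory}, Cambridge University Press, 1975.

\bibitem{bs} S. Beigi, P.\,W. Shor, On the complexity of computing zero-error and Holevo capacity of quantum channels, arXiv:0709.2090.

\bibitem{bmz} A. Bhattacharyya, A. Mehta, Y. Zhao, On the undecidability of quantum channel capacities, arXiv:2601.22471.

\bibitem{bclv} L. Bowen, M. Chapman, A. Lubotzky, T. Vidick, The Aldous--Lyons conjecture I: Subgroup tests, arXiv:2408.00110.

\bibitem{bcv} L. Bowen, M. Chapman, T. Vidick, The Aldous--Lyons conjecture II: Undecidability, arXiv:2501.00173.

\bibitem{cch} T.\,S. Cubitt, J. Chen, A.\,W. Harrow, Superactivation of the asymptotic zero-error classical capacity of a quantum channel, \emph{IEEE Trans. Inform. Theory} 57 (2011), 8114--8126.

\bibitem{dmr} K.\,R. Davidson, L.\,W. Marcoux, H. Radjavi, Transitive spaces of operators, \emph{Integral Equations Operator Theory} 61 (2008), 187--210.

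\bibitem{daws} M. Daws, Quantum graphs: different perspectives, homomorphisms and quantum automorphisms, \emph{Commun. Am. Math. Soc.} 4 (2024), 117--181.

\bibitem{duan} R. Duan, Super-activation of zero-error capacity of noisy quantum channels, arXiv:0906.2527.

\bibitem{dsw} R. Duan, S. Severini, A. Winter, Zero-error communication via quantum channels, noncommutative graphs, and a quantum Lov\'asz number, \emph{IEEE Trans. Inform. Theory} 59 (2013), 1164--1174.

\bibitem{edmonds} J. Edmonds, Submodular functions, matroids, and certain polyhedra, in \emph{Combinatorial structures and their applications}, Gordon and Breach, 1970, 69--87.

\bibitem{epg} D. Elkouss, D. P\'erez-Garc\'ia, Memory effects can make the transmission capability of a communication channel uncomputable, \emph{Nat. Commun.} 9 (2018), 1149.

\bibitem{ep} A.\,J. Engler, A. Prestel, \emph{Valued fields}, Springer, 2005.

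\bibitem{gl} S. Gribling, Y. Li, The Haemers bound of noncommutative graphs, \emph{IEEE J. Sel. Areas Inf. Theory} 1 (2020), 424--431.

\bibitem{mipre} Z. Ji, A. Natarajan, T. Vidick, J. Wright, H. Yuen, $\mathsf{MIP}^*=\mathsf{RE}$, arXiv:2001.04383.

\bibitem{mp} J.\,C. McConnell, J.\,J. Pettit, Crossed products and multiplicative analogues of Weyl algebras, \emph{J. London Math. Soc.} (2) 38 (1988), 47--55.

\bibitem{rado} R. Rado, A theorem on independence relations, \emph{Quart. J. Math. Oxford} 13 (1942), 83--89.

\bibitem{shirokov} M.\,E. Shirokov, On channels with positive quantum zero-error capacity having vanishing $n$-shot capacity, \emph{Quantum Inf. Process.} 14 (2015), 3057--3074.

\bibitem{weaver} N. Weaver, Quantum graphs as quantum relations, \emph{J. Geom. Anal.} 31 (2021), 9090--9112.

\bibitem{wcp} M.\,M. Wolf, T.\,S. Cubitt, D. P\'erez-Garc\'ia, Are problems in Quantum Information Theory (un)decidable?, arXiv:1111.5425.

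\bibitem{xiao} M. Xiao, The uncomputability of quantum capacity, arXiv:2612.19998.

\end{thebibliography}

\end{document}
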